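\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Lipschitz Hamiltonian stationary submanifolds]{Regularity of Lipschitz Hamiltonian stationary submanifolds without a Sobolev phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
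We prove that a Lipschitz Lagrangian submanifold of a symplectic manifold which is critical for volume under Hamiltonian variations is smooth near every point where it has a tangent plane. Its singular set is closed and locally of dimension less than $n$. Nothing is assumed about the Lagrangian phase or the size of the Lipschitz constant. We also give a necessary and sufficient condition on blow-ups for the phase to lie in $W^{1,2}$, and verify it under hypotheses that involve no derivative of the phase. The singular set then has the optimal dimension bound $n-5$.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a Hamiltonian stationary Lagrangian submanifold which is only Lipschitz is smooth near each point where it is differentiable, and hence on an open set of full measure. Bhattacharya-Chen-Warren \cite{BCW} proved smoothness when the submanifold is $C^1$, extending the result of Chen-Warren \cite{CW} in $\C^n$.

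Let $(M^{2n},\omega)$, $n\ge2$, be a symplectic manifold with a compatible metric $g$, so that $\omega(X,Y)=g(JX,Y)$ for an almost complex structure $J$. We call $L\subset M$ a \emph{Lipschitz Lagrangian submanifold} if each of its points lies in a Darboux chart in which $L$ is a graph
\[
\Gamma(u)=\{(x,Du(x)):x\in B\},\qquad u\in C^{1,1}(B),
\]
over a ball $B\subset\R^n$. Following Oh \cite{Oh}, $L$ is \emph{Hamiltonian stationary} if the first variation of its volume vanishes along the flow of every smooth Hamiltonian compactly supported in such a chart. We write $\operatorname{Sing}L$ for the closed set of points near which $L$ is not smooth.

The tangent plane of $\Gamma(u)$ has angles $-\frac\pi2<\alpha_1\le\dots\le\alpha_n<\frac\pi2$, whose sum $\theta$ is the \emph{phase}. In $\C^n$ the numbers $\tan\alpha_j$ are the eigenvalues of $D^2u$; the general definition is in section \ref{pre}. For a smooth graph, stationarity is equivalent to
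\begin{equation}\label{geo}
\dv_L(\nabla\theta-b)=0,
\end{equation}
where $b$ is bounded and vanishes in $\C^n$. For a Lipschitz graph, $\theta$ is only bounded and measurable, and so are the coefficients of \eqref{geo}. The variational problem still makes sense, but \eqref{geo} does not.

The strongest earlier results assume this difficulty away. Bhattacharya-Orriols-Skorobogatova \cite{BOS} proved that if $\theta\in W^{1,2}$ solves \eqref{geo} weakly, then $\operatorname{Sing}L$ has Hausdorff dimension at most $n-5$. They also constructed a special Lagrangian cone which attains the bound. Weak harmonicity of the phase is likewise a hypothesis in \cite{Bh} and \cite{BO}, and in Ding's Allard-type theorem for currents \cite{Ding}. Without it, partial regularity in general dimension was obtained by Bhattacharya-Skorobogatova \cite{BS} in $\C^n$ when $\|D^2u\|_{L^\infty}<1$, where volume is convex, and by Orriols \cite{Or} for Legendrian minimizers. For surfaces there is the theory of Schoen-Wolfson \cite{SW} and Pigati-Rivi\`ere \cite{PR}. It rests on a monotonicity formula which fails in higher dimensions \cite{Or}.

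Our approach has two parts. The double divergence equation studied in \cite{BCW} expresses stationarity for Hamiltonians that depend on $x$ alone. We also use Hamiltonians that are quadratic in the fiber variable. They give a Caccioppoli inequality relative to every quadratic polynomial, whatever the Lipschitz constant, and this leads to $\varepsilon$-regularity and strong compactness. Equation \eqref{geo} is then available on the regular set. The second part extends it across the singular set, which at first is not known to have zero capacity.

The first part gives the following result.

\begin{theorem}\label{main1}
Let $L$ be a Hamiltonian stationary Lipschitz Lagrangian submanifold of $(M^{2n},\omega,g)$. If some sequence of dilations of $L$ about $p\in L$, with factors tending to infinity, converges to a plane, then $L$ is smooth near $p$. Every point of $L$ has a neighborhood in which $\operatorname{Sing}L$ has Hausdorff dimension less than $n$. If $n=2$, then $L$ is smooth.
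\end{theorem}

For the second result, normalize the chart by an affine symplectic map that preserves the vertical direction, so that $p=0$ and $g(0)$ is euclidean. Put
\begin{equation}\label{resc}
u_{x_0,r}(x)=r^{-2}\big(u(x_0+rx)-u(x_0)-rDu(x_0)\cdot x\big).
\end{equation}
A \emph{blow-up at $p$} is a $C^1_{loc}(\R^n)$ limit of $u_{x_k,r_k}$ with $x_k\to0$ and $r_k\to0$. An entire graph in $\C^n$ \emph{has a plateau} if its phase is not constant, but equals its essential infimum almost everywhere on some ball. Recall that a set has Assouad dimension less than $n-1$ if, for some $C$ and $d<n-1$ and all $\rho<r$, its intersection with any ball of radius $r$ can be covered by $C(r/\rho)^d$ balls of radius $\rho$.

\begin{theorem}\label{main2}
Let $L$ be as in Theorem \ref{main1}, and let $p\in L$. Suppose that one of the following holds in some chart about $p$ in which $L=\Gamma(u)$.
\begin{enumerate}
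\item[(a)] For $\cH^{n-2}$-almost every $x$, the mean oscillation of $\theta$ on $B_r(x)$ tends to zero as $r\to0$.
\item[(b)] $\esssup\,(\theta-2\alpha_1)<\pi+\essinf\theta$.
\item[(c)] The singular set has Assouad dimension less than $n-1$.
\item[(d)] No blow-up at $p$ has a plateau.
\end{enumerate}
Then, in a neighborhood of $p$, the phase is a H\"older continuous $W^{1,2}$ solution of \eqref{geo}, and $\operatorname{Sing}L$ has Hausdorff dimension at most $n-5$. It is empty there if $n\le4$.
\end{theorem}

Condition (a) holds if $\theta$ is continuous, or VMO, or in $W^{1,2}$. By Lemma \ref{phase} the solutions considered in \cite{BOS} are Hamiltonian stationary. Thus Theorem \ref{main2} contains their dimension bound, and their cone shows that $n-5$ cannot be lowered. Condition (b) requires no continuity at all. In $\C^n$ it holds if $D^2u\ge-\lambda I$ and the oscillation of $\theta$ is less than $\pi-2\arctan\lambda$. Part (c) is a gap theorem for arbitrary $L$: near each point, the singular set has Hausdorff dimension at most $n-5$ or Assouad dimension at least $n-1$.

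Condition (b) covers the critical and supercritical range. For Lipschitz stationary graphs, this removes the Sobolev hypothesis from the large phase results of \cite{CW,BO,Ding}.

\begin{corollary}\label{cor}
If $L$ is as in Theorem \ref{main1} and $\theta\ge(n-2)\pi/2$ almost everywhere near $p$, then $L$ is smooth near $p$.
\end{corollary}

Condition (d) is also necessary for the conclusion of Theorem \ref{main2}, because a continuous phase becomes constant in every blow-up. We do not know whether stationary graphs with plateaus exist when $n\ge3$. In those dimensions, therefore, we do not prove the bound $n-5$ unconditionally.

Several of our tools have classical models. The Caccioppoli inequality is a Hamiltonian form of Allard's tilt estimate \cite{Al}, and the use of Hamiltonians involving the potential $u$ goes back to \cite{SW}. The passage to excess decay follows Evans \cite{Ev}; De Rosa-Tione \cite{DT} use a similar route for Lipschitz graphs with bounded anisotropic mean curvature. Porosity was used to bound singular sets of Lipschitz minimizers by Kristensen-Mingione \cite{KM}. The covering argument with two alternatives in section \ref{entire} is modeled on Bourgain's estimate for harmonic measure \cite{Bo}. For $n=2$ we use a Hamiltonian of Rivi\`ere \cite{Ri}; this case is close to \cite{PR} and is included because its proof is short.

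Section \ref{local} develops the local theory. Section \ref{entire} proves a Liouville theorem for the phase of entire solutions. Section \ref{manifold} deduces the results above.

\medskip
\textbf{Notations.} $B_r(x)$ is an open ball in $\R^n$, $B_r=B_r(0)$, and $(f)_{x,r}$ is the average of $f$ on $B_r(x)$. The euclidean metric is $g_e$, and $\|\cdot\|$ is the operator norm. Unless stated otherwise, constants $C$ depend only on $n$ and the number $K$ of Definition \ref{class}.

\section{Fourth order theory on a Riemannian ball}\label{local}

\subsection{Preliminaries}\label{pre}
We work in $\R^{2n}$ with $\omega=\sum dx_j\wedge dy_j$. The Hamiltonian field of $h$ is $X_h=J\nabla h=(-h_y,h_x)$. Let $\Phi(x)=(x,Du(x))$, let $\gamma=\Phi^*g$, and set
\[
a^{ij}=\sqrt{\det\gamma}\,\gamma^{ij},\qquad \cL=\partial_i(a^{ij}\partial_j\,\cdot\,).
\]
The first variation of volume along a compactly supported Lipschitz map $X:B\to\R^{2n}$ is
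\begin{equation}\label{dV}
\delta V(X)=\int_B a^{ij}\Big(g(\partial_i\Phi,\partial_jX)+\tfrac12(D_Xg)(\partial_i\Phi,\partial_j\Phi)\Big)dx.
\end{equation}

\begin{definition}\label{class}
Let $K\ge1$ and $\mu\ge0$. We write $(u,g)\in\cS(K,\mu)$ on $B$ if:
\begin{itemize}
\item $u\in C^{1,1}(B)$ and $\|D^2u\|\le K$ almost everywhere;
\item $g$ is a smooth compatible metric near $\Gamma(u)$, with $K^{-1}g_e\le g\le Kg_e$ and $|Dg|\le\mu$;
\item $\delta V(X_h\circ\Phi)=0$ for every smooth $h(x,y)$ that vanishes for $x$ outside a compact subset of $B$.
\end{itemize}
The set of points near which $u$ is not smooth is denoted by $\Sigma(u)$.
\end{definition}

The operator $\cL$ is uniformly elliptic, with constants depending on $n$ and $K$. The rescaling \eqref{resc}, with the metric whose coefficients are $g(\Phi(x_0)+r\,\cdot\,)$, takes $\cS(K,\mu)$ to $\cS(K,\mu r)$.

Stationarity extends to Hamiltonians
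\begin{equation}\label{adm}
h(x,y)=\tilde h(x,y,u(x)),\qquad \tilde h\text{ smooth and compactly supported in }x.
\end{equation}
Indeed, replace $u$ in the last slot by its mollifications. The resulting fields along $\Phi$ converge uniformly with bounded Lipschitz constants, and \eqref{dV} is continuous under this convergence.

We now define the phase. At each point, the $g$-orthogonal complement of the vertical plane is Lagrangian, so it is the graph of a symmetric matrix $N$. By compatibility,
\[
|(\xi,\xi')|_g^2=|T\xi|^2+|T^{-1}(\xi'-N\xi)|^2
\]
for a unique positive symmetric $T$. Both $T$ and $N$ depend smoothly on $g$. The symplectic map $(\xi,\xi')\mapsto(T\xi,T^{-1}(\xi'-N\xi))$ is an isometry onto $\C^n$. It takes the graph of a symmetric matrix $A$ to the graph of $\hat A=T^{-1}(A-N)T^{-1}$.

For $A=D^2u(x)$ and the metric at $\Phi(x)$, let $\tan\alpha_j$ be the eigenvalues of $\hat A$, and let $\theta=\sum\alpha_j$. These angles are unchanged by rescaling and by affine symplectic maps that preserve the vertical direction. Pulling back $dz_1\wedge\dots\wedge dz_n$ by the isometry at each point gives a smooth $(n,0)$-form $\Omega$, with $|d\Omega|\le C\mu$ and $\Omega|_{\Gamma(u)}=e^{i\theta}\mathrm{vol}$.

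For a constant metric, the volume integrand is $F(A)=\det T\,|\det(I+i\hat A)|$, and the Hamiltonians $h=\eta(x)$ give
\begin{equation}\label{dd}
\int DF(D^2u):D^2\eta\,dx=0.
\end{equation}
With $\hat\xi=T^{-1}\xi$ we have $F(A+t\,\xi\otimes\xi)=F(A)\,|1+it\,\hat\xi\cdot(I+i\hat A)^{-1}\hat\xi|$. Hence, for $\|A\|\le K$,
\begin{equation}\label{LH}
D^2F(A)[\xi\otimes\xi,\xi\otimes\xi]=F(A)\big(\hat\xi\cdot(I+\hat A^2)^{-1}\hat\xi\big)^2\ge C^{-1}|\xi|^4.
\end{equation}

The next computation is also in \cite[Section 3.2]{BOS}.

\begin{lemma}\label{phase}
Let $u$ and $g$ satisfy the first two conditions of Definition \ref{class}. There is a field $b$ with $|b|\le C\mu$ such that, if $\theta$ is $W^{1,2}$ near the $x$-support of $h$, then
\[
\delta V(X_h\circ\Phi)=-\int a^{ij}(\partial_i\theta-b_i)\,\partial_j(h\circ\Phi)\,dx.
\]
In particular, if $(u,g)\in\cS(K,\mu)$, then
\begin{equation}\label{eqtheta}
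\cL\theta=\partial_j(a^{ij}b_i)
\end{equation}
in $B\setminus\Sigma(u)$. This is the coordinate form of \eqref{geo}.
\end{lemma}

\begin{proof}
The flow of $X=X_h$ keeps $\Gamma=\Gamma(u)$ Lagrangian, and on a Lagrangian plane the volume form is the modulus of $\Omega$. Therefore
\[
\delta V=\operatorname{Re}\int_\Gamma e^{-i\theta}(d\iota_X\Omega+\iota_Xd\Omega)
=\operatorname{Re}\int_\Gamma e^{-i\theta}(i\,d\theta\wedge\iota_X\Omega+\iota_Xd\Omega).
\]
The normal part of $X$ is $J\nabla^\Gamma h$, so $\iota_X\Omega|_\Gamma=e^{i\theta}(\iota_{X^\top}+i\,\iota_{\nabla^\Gamma h})\mathrm{vol}$. The first term thus contributes $-\langle\nabla^\Gamma\theta,\nabla^\Gamma h\rangle$. Only the normal part of $X$ enters the second term. It is therefore linear in $\nabla^\Gamma h$, with coefficients bounded by $C\mu$, and it defines $b$.
\end{proof}

We use the De Giorgi-Nash-Moser theory for $\cL$ as presented in \cite[Chapter 8]{GT}. To a finite family of balls $B_{r_i}(x_i)$ we associate the cutoff
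\begin{equation}\label{cut}
\chi=\min_i\min\big\{1,(|x-x_i|/r_i-1)_+\big\},\qquad |D\chi|\le\max_i r_i^{-1}\mathbf 1_{B_{2r_i}(x_i)}.
\end{equation}
For the empty family we take $\chi=1$. The following is the usual removability of sets of zero capacity, cf.\ \cite{CW}.

\begin{lemma}\label{remove}
If $(u,g)\in\cS(K,\mu)$ on $B$ and $\cH^{n-2}(\Sigma(u))=0$, then $\theta\in W^{1,2}_{loc}(B)$ solves \eqref{eqtheta} weakly in $B$ and is locally H\"older continuous.
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(B)$. Covering $\Sigma(u)\cap\operatorname{supp}\zeta$, we find cutoffs \eqref{cut} that vanish near this set and tend to $1$ in $W^{1,2}(B)$. Testing \eqref{eqtheta} with $\chi^2\zeta^2\theta$ shows that $\chi\zeta\theta$ is bounded in $W^{1,2}$. So $\zeta\theta\in W^{1,2}$. Now test with $\chi\zeta$ and pass to the limit. H\"older continuity follows from \cite[Theorem 8.24]{GT}.
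\end{proof}

We quote two results.

\begin{theorem}[{\cite[Theorem 4.1]{BCW}}]\label{BCW}
An embedded $C^1$ Hamiltonian stationary Lagrangian submanifold without boundary, in a symplectic manifold with a compatible metric, is smooth.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.9]{Di}; see also \cite{NV,BOS}}]\label{SL}
If $v\in C^{1,1}(B)$ and $\Gamma(v)\subset\C^n$ has constant phase, then $\Sigma(v)$ has Hausdorff dimension at most $n-5$, and is empty if $n\le4$.
\end{theorem}

\subsection{Main local results}
For $(u,g)\in\cS(K,\mu)$ define
\[
E(x,r)=\fint_{B_r(x)}|D^2u-(D^2u)_{x,r}|^2+\mu r,\qquad
\cO(x,r)=\fint_{B_{4r}(x)}|\theta-(\theta)_{x,4r}|.
\]

\begin{theorem}\label{eps}
There is $\varepsilon_1(n,K)>0$ such that, if $(u,g)\in\cS(K,\mu)$ on $B_r(x_0)$ and $E(x_0,r)\le\varepsilon_1$, then $u$ is smooth in $B_{r/4}(x_0)$. Moreover, for any $(u,g)\in\cS(K,\mu)$, the function $u$ is smooth near each point where $Du$ is differentiable. In particular $|\Sigma(u)|=0$.
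\end{theorem}

\begin{theorem}\label{cpt}
Let $(u_k,g_k)\in\cS(K,\mu_k)$ on $B$. Suppose that $\mu_k\to0$, that $g_k\circ\Phi_k\to g_e$ uniformly, and that $u_k\to v$ in $C^1_{loc}(B)$. Then $D^2u_k\to D^2v$ in $L^2(B)$, the phases converge in $L^2(B)$, and $(v,g_e)\in\cS(K,0)$. If $x_k\in\Sigma(u_k)$ and $x_k\to x\in B$, then $x\in\Sigma(v)$.
\end{theorem}

\begin{theorem}\label{cover}
Let $s\ge0$ and $s>n-5$. There is $\varepsilon_2(n,K,s)>0$ with the following property. Suppose that $(u,g)\in\cS(K,\mu)$ on a ball containing $B_{4r}(x)$, and
\begin{equation}\label{calm}
\cO(x,r)\le\varepsilon_2,\qquad \mu r\le\varepsilon_2,\qquad \sup_{B_{4r}(x)}|g\circ\Phi-g_e|\le\varepsilon_2.
\end{equation}
Then any $Y\subset\Sigma(u)\cap B_r(x)$ is covered by a finite, possibly empty, family of balls $B_{r_i}(x_i)$ with
\[
x_i\in Y,\qquad r_i\le r/4,\qquad \sum r_i^s\le r^s/2.
\]
Consequently, the set of $x\in\Sigma(u)$ at which \eqref{calm} holds for all sufficiently small $r$ has $\cH^s$ measure zero.
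\end{theorem}

\subsection{Proof of Theorem \ref{eps}}
The key estimate is the following.

\begin{proposition}\label{cacc}
Let $(u,g)\in\cS(K,\mu)$ on $B_r$. Let $q$ be a polynomial of degree at most two, and put $w=u-q$. Suppose that $\|D^2q\|\le2K$ and that $|Dw|\le2Kr$ on $B_r$. Then
\[
\fint_{B_{r/2}}|D^2w|^2\le C\fint_{B_r}\Big(\frac{|Dw|^2}{r^2}+\frac{w^2}{r^4}\Big)+C\mu^2r^2.
\]
\end{proposition}

\begin{proof}
Let $A=D^2q$, let $P=\{(\xi,A\xi)\}$, and let $g_0$ be the constant metric $g(\Phi(0))$. Let $\Pi$ be the $g_0$-orthogonal projection onto $P^\perp$. By compatibility $P^\perp$ is Lagrangian. The symplectic map $(\xi,\xi')\mapsto(\xi,\xi'-A\xi)$ takes $P$ to the horizontal plane, so it takes $P^\perp$ to $\{(-S\nu,\nu):\nu\in\R^n\}$ for a \emph{symmetric} matrix $S$. Thus
\[
\Pi(0,\nu)=(-S\nu,\ \nu-AS\nu).
\]
This shows that $\|S\|\le C$ and $|\nu|\le C|\Pi(0,\nu)|$. Set
\[
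h_0(x,y)=w(x)+\tfrac12\,(y-Dq(x))\cdot S\,(y-Dq(x)).
\]
On the graph $y-Dq=Dw$, and therefore $X_{h_0}\circ\Phi=\Pi(0,Dw)$.

Choose $\zeta\in C_c^\infty(B_r)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{r/2}$, and $r|D\zeta|+r^2|D^2\zeta|\le C$. The Hamiltonian $\zeta^4h_0$ has the form \eqref{adm}. Its field along $\Phi$ is
\[
X=\zeta^4\,\Pi(0,Dw)+\big(w+\tfrac12Dw\cdot SDw\big)\,(0,D(\zeta^4)).
\]
Put $W=|Dw|/r+|w|/r^2$. Note that $\Pi(0,\partial_jDw)=\Pi\,\partial_j\Phi$. Since $|D^2w|\le C$ and $|Dw|\le Cr$, we get
\[
\partial_jX=\zeta^4\,\Pi\,\partial_j\Phi+R_j,\qquad |R_j|\le C\zeta^2W,\qquad |X|\le CrW.
\]

For a symmetric matrix $A'$ let $Z^j(A')=a_0^{ij}(A')\,(e_i,A'e_i)$, where $a_0^{ij}(A')$ is the coefficient $a^{ij}$ of the graph of $A'$ in the metric $g_0$. This is a smooth function of $A'$, and $Z^j(A)\in P$. We freeze the metric in $\delta V(X)=0$ and use $\int\partial_jX=0$ to obtain
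\[
\int g_0\big(Z^j(D^2u)-Z^j(A),\partial_jX\big)\le C\mu\int(r|DX|+|X|).
\]
Because $Z^j(A)$ is orthogonal to the range of $\Pi$,
\[
g_0\big(Z^j(D^2u)-Z^j(A),\Pi\,\partial_j\Phi\big)=a_0^{ij}(D^2u)\,g_0(\Pi\,\partial_i\Phi,\Pi\,\partial_j\Phi)\ge C^{-1}|D^2w|^2.
\]
Also $|Z^j(D^2u)-Z^j(A)|\le C|D^2w|$. Hence
\[
\int\zeta^4|D^2w|^2\le C\int\zeta^2|D^2w|\,(W+\mu r)+C\mu r\int_{B_r}W,
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{decay}
There are $\tau\in(0,\frac18)$ and $\varepsilon_0>0$, depending on $n$ and $K$, such that if $(u,g)\in\cS(K,\mu)$ on $B_r(x)$ and $E(x,r)\le\varepsilon_0$, then $E(x,\tau r)\le\frac12E(x,r)$.
\end{proposition}

\begin{proof}
The number $\tau$ is fixed below. If no $\varepsilon_0$ works, rescaling gives $(u_k,g_k)\in\cS(K,\mu_k)$ on $B_1$ with
\[
0<\sigma_k^2:=E_k(0,1)\to0,\qquad E_k(0,\tau)>\sigma_k^2/2.
\]
Choose quadratic polynomials $q_k$ so that $u_k-q_k$ and its first and second derivatives have mean zero. Put $A_k=D^2q_k$ and $v_k=(u_k-q_k)/\sigma_k$. By the Poincar\'e inequality, $v_k$ is bounded by $C$ in $W^{2,2}(B_1)$. Along a subsequence, $v_k\to v$ weakly in $W^{2,2}$ and strongly in $W^{1,2}$, $A_k\to A$, and the constant metrics $g_k(\Phi_k(0))$ converge. Let $F_k\to F$ be their volume integrands.

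For $\eta\in C_c^\infty(B_1)$, stationarity with $h=\eta(x)$ gives
\[
\int DF_k(D^2u_k):D^2\eta=O(\mu_k)=O(\sigma_k^2).
\]
Since the Hessians of $u_k$ are bounded,
\[
DF_k(D^2u_k)=DF_k(A_k)+\sigma_kD^2F_k(A_k)[D^2v_k,\cdot\,]+O(\sigma_k^2|D^2v_k|^2).
\]
Dividing by $\sigma_k$, we find $\int D^2F(A)[D^2v,D^2\eta]=0$. By \eqref{LH} this is a scalar elliptic equation with constant coefficients. So $v$ is smooth, and its $C^3(B_{1/2})$ norm is at most $C$.

Let $Q$ be the second order Taylor polynomial of $v$ at $0$. The functions $D(u_k-q_k)$ are uniformly Lipschitz and tend to zero in $L^2$, hence uniformly. For large $k$ we may therefore apply Proposition \ref{cacc} on $B_{2\tau}$ with $q=q_k+\sigma_kQ$. Using $\mu_k\le\sigma_k^2$, we get
\[
\limsup_k\frac{E_k(0,\tau)}{\sigma_k^2}\le C\fint_{B_{2\tau}}\Big(\frac{|D(v-Q)|^2}{\tau^2}+\frac{(v-Q)^2}{\tau^4}\Big)+\tau\le C\tau^2+\tau.
\]
This is a contradiction if $\tau$ is fixed with $C\tau^2+\tau<\frac12$.
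\end{proof}

\begin{proof}[Proof of Theorem \ref{eps}]
Take $\varepsilon_1=2^{-n}\varepsilon_0$. Then $E(x,r/2)\le\varepsilon_0$ for all $x\in B_{r/2}(x_0)$, and so $E(x,\tau^jr/2)\le2^{-j}\varepsilon_0$ for all $j$. By Campanato's criterion, $D^2u$ is H\"older continuous on $B_{r/4}(x_0)$. Theorem \ref{BCW} gives smoothness.

If $Du$ is differentiable at $x_0$, apply Proposition \ref{cacc} on $B_r(x_0)$ with the Taylor polynomial of $u$. It shows that $E(x_0,r/2)\to0$ as $r\to0$. The last assertion follows from Rademacher's theorem.
\end{proof}

\subsection{Proofs of Theorems \ref{cpt} and \ref{cover}}

\begin{proof}[Proof of Theorem \ref{cpt}]
Let $f$ be a weak-$*$ limit in $L^\infty$ of a subsequence of $|D^2u_k-D^2v|^2$. Let $x_0$ be a Lebesgue point of $f$ and of $D^2v$ at which $Dv$ is differentiable. Let $q$ be the second order Taylor polynomial of $v$ there. For small $r$, Proposition \ref{cacc} applies to $u_k-q$ on $B_r(x_0)$ once $k$ is large. Letting $k\to\infty$ gives
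\[
\fint_{B_{r/2}(x_0)}f\le C\fint_{B_r(x_0)}\Big(|D^2(v-q)|^2+\frac{|D(v-q)|^2}{r^2}+\frac{(v-q)^2}{r^4}\Big).
\]
The right side tends to zero with $r$. Hence $f=0$ almost everywhere, and the Hessians converge in $L^2$. Since they are bounded, the phases converge and we can pass to the limit in \eqref{dV}.

If $v$ is smooth near $x$, its excess on some $B_r(x)$ is less than $\varepsilon_1$. The same then holds for $u_k$ with $k$ large, so $\Sigma(u_k)$ misses $B_{r/4}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Suppose the first assertion fails for $\varepsilon_2=1/k$. After rescaling we have solutions $u_k$ on $B_4$ and sets $Y_k\subset\Sigma(u_k)\cap B_1$ with no such cover. By Theorem \ref{cpt}, a subsequence converges to a function $v$ of constant phase. By Theorem \ref{SL}, the compact set $\Sigma(v)\cap\overline B_1$ has a finite cover by open balls of radii $\rho_i\le\frac18$ with $\sum(2\rho_i)^s\le\frac12$. For $n\le4$ we use no balls.

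By Theorem \ref{cpt}, these balls cover $Y_k$ for large $k$. Discard those that miss $Y_k$, recenter the others at points of $Y_k$, and double their radii. This is a cover of the required kind, a contradiction.

For the second assertion, let $Y^j$ be the set of $x\in\Sigma(u)$ at which \eqref{calm} holds for all $r\le1/j$. Cover $Y^j$ by finitely many balls of radius $1/j$ centered in $Y^j$. Apply the first assertion to the part of $Y^j$ in each ball, and iterate. At each step, both the largest radius and the sum of the $s$-th powers of the radii are at least halved. So $\cH^s(Y^j)=0$ for every $j$.
\end{proof}

\section{The phase of an entire solution}\label{entire}

An \emph{entire solution} is a function $v$ on $\R^n$ with $v(0)=0$, $Dv(0)=0$, and $(v,g_e)\in\cS(K,0)$ on every ball. Its phase satisfies $\cL\theta=0$ off the closed null set $\Sigma(v)$.

\begin{theorem}\label{liou}
Let $\cT$ be a family of entire solutions with a common bound $K$, closed under the rescalings \eqref{resc} and under $C^1_{loc}$ limits. If no member of $\cT$ has a plateau, then every member has constant phase.
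\end{theorem}

\subsection{Proof of Theorem \ref{liou}}
Let $\varepsilon_2=\varepsilon_2(n,K,n-2)$. Call a ball $B_r(x)$ \emph{calm} if $\cO(x,r)\le\varepsilon_2$, and \emph{rough} otherwise. In a calm ball the singular set is small, by Theorem \ref{cover}. In a rough ball, the set where $\theta$ is nearly minimal is small:

\begin{lemma}\label{thin}
For every $\kappa>0$ there are $R\ge4$ and $\delta>0$ with the following property. If $v\in\cT$, the ball $B_r(x)$ is rough, and $\theta\ge c$ almost everywhere on $B_{Rr}(x)$, then
\[
|\{\theta<c+\delta\}\cap B_{4r}(x)|\le\kappa|B_{4r}|.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_k,c_k$ with $R=k$ and $\delta=1/k$, and we may take $B_r(x)=B_1$. The $c_k$ are bounded. By Theorem \ref{cpt}, a subsequence converges to $v\in\cT$ and $c\in\R$ with
\[
\theta\ge c\ \text{ a.e.\ on }\R^n,\qquad \cO(0,1)\ge\varepsilon_2,\qquad |\{\theta=c\}\cap B_4|\ge\kappa|B_4|.
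\]
Since $|\Sigma(v)|=0$, we have $\theta=c$ at a regular point. By the strong maximum principle, $\theta=c$ near that point. Thus $v$ has a plateau, a contradiction.
\end{proof}

We need a standard fact. Let $U,O$ be open, and let $Z\in W_0^{1,2}(U)$ be extended by zero. If $Z\ge0$ in $O$ and $\cL Z=0$ in $U\cap O$, then $Z$ is a subsolution in $O$. To see this, test with $\eta\min\{Z/\epsilon,1\}$, where $0\le\eta\in C_c^\infty(O)$, and let $\epsilon\to0$. If $B_{3r}(x)\subset O$, local boundedness of subsolutions then gives
\begin{equation}\label{sub}
\sup_{B_{2r}(x)}Z\le C_0\Big(\frac{|U\cap B_{4r}(x)|}{|B_{4r}|}\Big)^{1/2}\sup_{B_{3r}(x)}Z,
\end{equation}
where $C_0=C_0(n,K)$ and the suprema are essential. Fix $\kappa$ so that $9^nC_0\sqrt\kappa\le\frac12$, and take $R,\delta$ from Lemma \ref{thin}.

The next result is a minimum principle that holds across the singular set.

\begin{proposition}\label{growth}
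Let $v\in\cT$. If $B_1$ is rough and $\theta\ge c$ almost everywhere on $B_{R+4}$, then $\theta\ge c+\delta/2$ almost everywhere on $B_1$.
\end{proposition}

\begin{proof}
Set
\[
Y=\Sigma(v)\cap\overline B_4,\qquad U=\{x\in B_4\setminus Y:\theta(x)<c+\delta\},\qquad f=c+\delta-\theta.
\]
The set $U$ is open, and we may assume it is nonempty. In $U$ we have $\cL f=0$ and $0<f\le\delta$. By Lemma \ref{thin},
\begin{equation}\label{Uthin}
|U\cap B_{4r}(x)|\le\kappa|B_{4r}|\quad\text{if $B_r(x)$ is rough, $|x|\le4$ and $r\le1$.}
\end{equation}

Choose a smooth $\psi$ with $0\le\psi\le1$, $\psi=0$ on $B_3$, and $\psi=1$ outside $B_{7/2}$. Solve $\cL H=0$ in $U$ with $H-\delta\psi\in W_0^{1,2}(U)$. Then $0\le H\le\delta$. Applying \eqref{sub} and \eqref{Uthin} to $H-\delta\psi$, with $O=B_3$, gives $H\le\delta/2$ on $U\cap B_1$. It therefore suffices to show that
\[
w=(f-H)_+
\]
vanishes in $U$.

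Suppose instead that $w>0$ on a closed ball $B'\subset U$. Let $G\in W_0^{1,2}(U)$ solve $-\cL G=\mathbf 1_{B'}$, and extend it by zero. It is bounded and nonnegative, and it is a subsolution outside $B'$.

\emph{Step 1: a cover of $Y$ adapted to $G$.} Give the ball $B_r(x)$ the weight
\[
m(x,r)=r^{n-2}\sup_{B_{4r}(x)}G.
\]
Consider balls with $x\in Y$, $r\le1$ and $4r<\operatorname{dist}(Y,B')$. We claim that $Y\cap B_r(x)$ has a finite cover by balls centered in $Y\cap B_r(x)$, of radii at most $r/4$, with total weight at most $m(x,r)/2$.

Any such smaller ball satisfies $B_{4r_i}(x_i)\subset B_{2r}(x)$. If $B_r(x)$ is calm, the claim thus follows from Theorem \ref{cover}. If it is rough, use the balls of radius $r/4$ about a maximal $r/4$-separated subset of $Y\cap B_r(x)$. There are at most $9^n$ of them. By \eqref{sub} and \eqref{Uthin}, their total weight is at most
\[
9^nr^{n-2}\sup_{B_{2r}(x)}G\le9^nC_0\sqrt\kappa\;m(x,r)\le m(x,r)/2.
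\]
This proves the claim.

By iteration, $Y$ has finite covers of arbitrarily small total weight. Let $\chi$ be the cutoff \eqref{cut} of such a cover. It vanishes near $Y$ and equals $1$ on $B'$. The energy estimate for nonnegative subsolutions gives
\[
\int_{B_{2r_i}(x_i)}|DG|^2\le Cr_i^{n-2}\sup_{B_{4r_i}(x_i)}G^2.
\]
Consequently
\begin{equation}\label{small}
\int\big(G|D\chi|^2+|D\chi||DG|\big)\le C\sum_i m(x_i,r_i).
\end{equation}

\emph{Step 2: comparison.} The phase is smooth near $\overline B_4\cap\operatorname{supp}\chi$, so $D(f-H)$ is square integrable on $U\cap\operatorname{supp}\chi$. Write
\[
\chi(f-H)=\chi(1-\psi)f-\chi(H-\delta\psi)-\chi\psi(\delta-f).
\]
The first term on the right is Lipschitz and vanishes on $\partial U$. The second lies in $W_0^{1,2}(U)$. Finally, $\chi\psi(\delta-f)\ge0$ in $U$. So the positive part $\chi w$ of the left side lies in $W_0^{1,2}(U)$, and it is bounded.

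We may therefore test $\cL(f-H)=0$ with $\chi^2wG$, and $-\cL G=\mathbf 1_{B'}$ with $\chi^2w^2/2$. With inner products and norms taken with respect to $a^{ij}$, this gives
\begin{align*}
0&=\int_U\chi^2G|Dw|^2+\chi^2w\langle Dw,DG\rangle+2\chi wG\langle D\chi,Dw\rangle,\\
\frac12\int_{B'}w^2&=\int_U\chi^2w\langle Dw,DG\rangle+\chi w^2\langle D\chi,DG\rangle.
\end{align*}
Subtract the first identity from the second and complete the square. Since $w\le\delta$,
\[
\frac12\int_{B'}w^2\le\delta^2\int_U\big(G|D\chi|^2+|D\chi||DG|\big).
\]
By \eqref{small}, the right side can be made arbitrarily small. This contradicts $w>0$ on $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Fix $v\in\cT$ and $x\in\R^n$, and let $\ell(r)=\essinf_{B_r(x)}\theta$. If $B_r(x)$ is rough, Proposition \ref{growth} applied to $v_{x,r}$ gives
\[
\ell(r)\ge\ell((R+4)r)+\delta/2.
\]
But $\ell$ is monotone and bounded, so it has a limit as $r\to0$. Hence all sufficiently small balls about $x$ are calm. Since $x$ is arbitrary, Theorem \ref{cover} gives $\cH^{n-2}(\Sigma(v))=0$. By Lemma \ref{remove}, $\theta$ is a bounded weak solution of $\cL\theta=0$ on $\R^n$. It is constant by the Harnack inequality.
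\end{proof}

\subsection{A condition that excludes plateaus}
We subtract a null Lagrangian from the volume, so that \eqref{dd} becomes the adjoint of a second order elliptic equation. The barrier argument that follows is familiar from the theory of nonnegative adjoint solutions \cite{FS}.

\begin{proposition}\label{barrier}
Let $v$ be an entire solution and $c=\essinf\theta$. If $\esssup(\theta-2\alpha_1)<\pi+c$, then $v$ has no plateau.
\end{proposition}

\begin{proof}
The function $F_c(A)=\operatorname{Re}\big(e^{-ic}\det(I+iA)\big)$ is an affine combination of minors. So \eqref{dd} holds for $v$ with $F_c$ in place of $F$, and hence with $F-F_c$.

Put $\varphi=(\theta-c)/2\ge0$. In an eigenbasis of $D^2v$, the matrices $DF$ and $DF_c$ are diagonal, with entries $F\cos\alpha_j\sin\alpha_j$ and $F\cos\alpha_j\sin(\alpha_j-2\varphi)$. Therefore
\begin{equation}\label{adj}
\int\sin\varphi\;\mathcal M:D^2\eta\,dx=0\qquad\text{for all }\eta\in C_c^2(\R^n),
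\end{equation}
where $\mathcal M$ is symmetric with eigenvalues $2F\cos\alpha_j\cos(\alpha_j-\varphi)$. By hypothesis there is $\sigma>0$ with
\[
-\tfrac\pi2+\sigma\le\alpha_j-\varphi\le\arctan K.
\]
So $\mathcal M$ is bounded and uniformly positive definite, and $0\le\varphi<\pi$.

Suppose that $\varphi=0$ almost everywhere on a ball, which we may take to be $B_\rho$. For $r>\rho$ and $k\ge3$ let $\eta=(r^2-|x|^2)_+^k$. In $B_r$,
\[
D^2\eta=k(r^2-|x|^2)^{k-2}\big(4(k-1)\,x\otimes x-2(r^2-|x|^2)I\big).
\]
For large $k$ we get $\mathcal M:D^2\eta>0$ on $B_r\setminus B_\rho$. Then \eqref{adj} forces $\varphi=0$ almost everywhere on $B_r$. Since $r$ is arbitrary, the phase is constant.
\end{proof}

\subsection{Dimension two}

\begin{proposition}\label{two}
If $n=2$, every entire solution $v$ is smooth near the origin.
\end{proposition}

\begin{proof}
For $z=(x,y)$ with $x\ne0$, set
\[
s=\tfrac12|z|^2,\qquad t=x\cdot y-2v(x),\qquad \beta=\arctan(t/s).
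\]
The function $\beta$ is the Hamiltonian of \cite{Ri}. At points of $\Gamma=\Gamma(v)$, the ambient gradients of $s$ and $t$ are $z$ and $Jz$. So $X_\beta=-(sz+tJz)/(s^2+t^2)$ there. Let $\nabla$ be the gradient on $\Gamma$. Since $\Gamma$ is Lagrangian, $|\nabla s|^2+|\nabla t|^2=2s$ and $\dv_\Gamma Jz=0$. Together with $\dv_\Gamma z=2$, this gives
\[
-\dv_\Gamma X_\beta=\frac{2(|\nabla s|^2+|\nabla t|^2)}{s^2+t^2}-\frac{2|s\nabla s+t\nabla t|^2}{(s^2+t^2)^2}=2|\nabla\beta|^2.
\]

Use $h=\zeta(x)\beta$ in \eqref{adm}, where $\zeta$ is a standard cutoff equal to $1$ on $B_1\setminus B_r$ and supported in $B_2\setminus B_{r/2}$. We have $|D(X_h\circ\Phi)|\le C|x|^{-2}$, so the two transition annuli contribute at most $C$. Letting $r\to0$ shows that $\beta\circ\Phi$ has finite Dirichlet integral on $B_1\setminus\{0\}$.

Suppose that $0\in\Sigma(v)$, and let $v_0$ be a limit of $v_{0,r_k}$ with $r_k\to0$. By Theorem \ref{cpt}, $v_0$ is an entire solution and $0\in\Sigma(v_0)$. By scale invariance, its function $\beta$ is constant on its graph minus the origin. Along each ray,
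\[
r\partial_r(v_0/r^2)=t/r^2=(s/r^2)\tan\beta.
\]
Here $s/r^2\ge\frac12$ and $v_0/r^2$ is bounded. So $\beta=0$, and $v_0$ is homogeneous of degree two. In particular $D^2v_0(x)\,x=Dv_0(x)$ almost everywhere.

Let $e\ne0$, and let $v_1$ be a limit of $(v_0)_{e,r_k}$ with $r_k\to0$. Then $D^2v_1\,e$ is constant. So $D^2v_1=A+\lambda(x\cdot\nu)\,\nu\otimes\nu$, where $A$ is constant and $\nu\perp e$ is a unit vector. By \eqref{dd}, $DF(D^2v_1):\nu\otimes\nu$ is an affine function of $x\cdot\nu$. It is bounded, hence constant. By \eqref{LH}, $\lambda$ is constant. Thus $v_1$ is smooth, and $e\notin\Sigma(v_0)$ by Theorem \ref{cpt}.

The phase of $v_0$ is now a smooth solution of $\cL\theta=0$ on $\R^2\setminus\{0\}$, homogeneous of degree zero. It attains its maximum, so it is constant. By Theorem \ref{SL}, $v_0$ is smooth, a contradiction.
\end{proof}

\section{Lipschitz stationary submanifolds in a symplectic manifold}\label{manifold}

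Fix $p\in L$ and a chart in which $L=\Gamma(u)$. By a translation and the linear map of section \ref{pre}, we arrange that $p=0$ and $g(0)=g_e$. This does not affect any of the hypotheses. A Hamiltonian may be cut off away from the graph without changing the first variation. Hence $(u,g)\in\cS(K,\mu)$ on a small ball about $0$, for some $K$ and $\mu$.

Let $\cT_p$ be the set of blow-ups at $p$. By the Arzel\`a-Ascoli theorem, every sequence $u_{x_k,r_k}$ with $x_k\to0$ and $r_k\to0$ subconverges to a member of $\cT_p$. Theorem \ref{cpt} applies to this convergence on every ball. So $\cT_p$ consists of entire solutions. It is closed under rescaling, and under limits by a diagonal argument.

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{cpt}, $L$ is smooth near $p$ as soon as one limit of $u_{0,r_k}$, $r_k\to0$, is smooth near $0$. This is the case if the limit graph is a plane. By Proposition \ref{two}, it is always the case if $n=2$.

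For the dimension bound, we claim that there is an integer $k\ge2$ with the following property: whenever a coordinate cube in $B_{1/k}$ is divided into $k^n$ equal subcubes, one of them misses $\Sigma(u)$. Otherwise we rescale a sequence of offending cubes to unit size. By Theorem \ref{cpt}, we obtain a blow-up that is singular on a whole cube. This contradicts Theorem \ref{eps}.

Iterating the claim shows that, near $0$, the dimension of $\Sigma(u)$ is at most $\log(k^n-1)/\log k<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first show that (b) and (c) each imply (d). Let $v=\lim u_k\in\cT_p$, where $u_k=u_{x_k,r_k}$. We may assume that the Hessians converge almost everywhere.

Under (b), the angles converge almost everywhere. So the essential infimum of the phase of $v$ is at least that of $u$, and the essential supremum of $\theta-2\alpha_1$ for $v$ is at most that for $u$. By Proposition \ref{barrier}, $v$ has no plateau.

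Under (c), pass to a subsequence along which $\Sigma(u_k)$ converges in the Kuratowski sense to a closed, possibly empty, set $Y$. The covering bound in (c) is scale invariant and passes to $Y$. So $\cH^{n-1}(Y)=0$, and $\R^n\setminus Y$ is connected. On each open set compactly contained in $\R^n\setminus Y$, the phases of $u_k$ solve \eqref{eqtheta} for large $k$, with $|b|\le C\mu r_k$. They are therefore locally bounded in $W^{1,2}$. The coefficients $a^{ij}$ converge boundedly almost everywhere, so the phase of $v$ solves $\cL\theta=0$ weakly in $\R^n\setminus Y$. By the strong maximum principle, $v$ has no plateau.

Next suppose that (d) holds. By Theorem \ref{liou}, every member of $\cT_p$ has constant phase. By Theorem \ref{cpt}, it follows that
\[
\cO(x,r)\to0\qquad\text{as }(x,r)\to(0,0).
\]
Take $s=n-2$ in Theorem \ref{cover}. The last two conditions in \eqref{calm} hold whenever $|x|$ and $r$ are small. So \eqref{calm} holds at every $x$ near $0$, for all small $r$. Under (a), the same is true at $\cH^{n-2}$-almost every $x$ near $0$.

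In all cases, then, Theorem \ref{cover} gives $\cH^{n-2}(\Sigma(u)\cap B_\rho)=0$ for some $\rho>0$. By Lemma \ref{remove}, $\theta$ is a locally H\"older continuous $W^{1,2}_{loc}$ solution of \eqref{eqtheta} in $B_\rho$.

Finally, let $s\ge0$ with $s>n-5$, and let $x_0\in B_\rho$. Normalize the chart at $\Phi(x_0)$. Since $\theta$ is continuous, \eqref{calm} holds for this $s$ on all small balls near the new origin. By Theorem \ref{cover}, $\Sigma(u)$ is $\cH^s$-null near $x_0$. Hence $\cH^s(\Sigma(u)\cap B_\rho)=0$. This is the dimension bound. For $n\le4$, the choice $s=0$ shows that the set is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Near $p$ the angles stay away from $\pm\pi/2$. Therefore
\[
\esssup(\theta-2\alpha_1)\le\esssup\sum_j|\alpha_j|<\frac{n\pi}2\le\pi+\essinf\theta,
\]
and (b) holds. By Theorem \ref{main2}, $\theta$ is continuous near $p$. So a limit $v$ of $u_{0,r_k}$, $r_k\to0$, has a constant phase, which is at least $(n-2)\pi/2$. Being $C^{1,1}$, $v$ is a viscosity solution of the special Lagrangian equation with this phase. Such solutions are smooth by Wang-Yuan \cite{WY}. By Theorem \ref{cpt}, $L$ is smooth near $p$.
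\end{proof}

\end{document}
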